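\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\title[Multiplicities of isogeny factors of Jacobians]{On multiplicities of isogeny factors of Jacobians over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that the genus of a curve over a number field is bounded once the simple isogeny factors of its Jacobian are prescribed. The bound is unconditional and effective, and up to a logarithm it is linear in the degree of the field and in the Faltings height of the factors. Earlier results in this direction relied on Sato--Tate equidistribution or on special hypotheses on the factors. Our bound follows from a more general estimate: for a Jacobian $J$ of dimension $g$ and any abelian variety $A$ over a number field $K$, the rank of $\Hom_K(J,A)$ is $O(g^{2/3}\dim A)$, with an explicit dependence on $[K:\Q]$ and on $h_F(J)/g$. The proof uses the arithmetic Hodge index theorem at a single archimedean place instead of reduction modulo primes.
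\end{abstract}
\maketitle

\section{Introduction}
Ekedahl and Serre \cite{ES93} asked whether a complex curve has bounded genus if its Jacobian is isogenous to a product of elliptic curves. Their example of genus $1297$ was recently surpassed by one of genus $1777$ due to Auffarth \cite{Auf26}. Over a fixed finite field the genus is bounded, by work of Tsfasman--Vl\u{a}du\c{t} \cite{TV97} and Serre \cite{Ser97}. In this paper we solve the corresponding problem over number fields for Jacobians with prescribed isogeny factors, and we obtain a power-saving bound for the multiplicity of an isogeny factor in any Jacobian.

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge 2$ over a number field $K$. We write $J$ for its Jacobian, $d_K=[K:\Q]$, and $h_F$ for the stable Faltings height. Suppose that $J$ is $K$-isogenous to $E^g$ for a given elliptic curve $E$. The result over finite fields does not bound $g$, because the reduction of $X$ at a given prime may be a tree of curves of small genus. Kukulies \cite{Kuk10} overcame this over function fields by counting the nodes of these trees at many primes. Chen, Lu and Zuo \cite{CLZ17} carried the argument over to number fields. They bounded $g$ if $E$ satisfies the Sato--Tate conjecture, and they also treated products of CM abelian varieties under boundedness assumptions. Park \cite{Par17} obtained results without the Sato--Tate conjecture under hypotheses on supersingular reduction. Our first theorem needs no such hypothesis and allows factors of any dimension.

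\begin{Thm}\label{genusbound}
For every integer $b\ge 1$ there is an effectively computable constant $c(b)$ with the following property. Let $B$ be an abelian variety of dimension $b$ over a number field $K$. If $X$ is a curve of genus $g\ge 2$ over $K$ whose Jacobian is $K$-isogenous to an abelian subvariety of a power of $B$, then
$$g\le c(b)\, d_K\bigl(\max\{1,h_F(B)\}+\log d_K\bigr).$$
\end{Thm}

Together with Faltings' finiteness theorem, this gives a statement of Shafarevich type in which the genus is not fixed. We stress that the curves may have bad reduction anywhere.

\begin{Cor}\label{shafarevich}
Fix a number field $K$, a finite set $S$ of places of $K$ and an integer $b\ge 1$. Among the curves over $K$ of all genera $g\ge 2$, only finitely many have a Jacobian with good reduction outside $S$ whose $K$-simple factors all have dimension at most $b$.
\end{Cor}

Our second application concerns Picard numbers. For a complex curve $X$, the Picard number of $X\times X$ equals $h^{1,1}(X\times X)$ if and only if $J$ is isogenous to a power of an elliptic curve with complex multiplication. Beauville \cite{Bea14} calls these the curves with maximal correspondences and gives examples up to genus $10$.

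\begin{Cor}\label{maximal}
Let $\epsilon>0$.
\begin{enumerate}
\item[(a)] If $X$ is a curve of genus $g\ge 2$ over a number field $K$ and $J$ is $K$-isogenous to a power of an elliptic curve with complex multiplication, then $g\ll_\epsilon d_K^{1+\epsilon}$.
\item[(b)] If $X$ is a complex curve of genus $g\ge 2$ with maximal correspondences and $D$ is the discriminant of the centre of $\End(J)$, then $g\ll_\epsilon |D|^{1/2+\epsilon}$.
\end{enumerate}
\end{Cor}

We do not answer the original question of Ekedahl and Serre, in which neither the field of definition nor the elliptic curves are restricted. Nor do we show that curves with maximal correspondences have bounded genus.

We now come to the main result, in which nothing is assumed about the decomposition of $J$. We put
$$h(X)=\max\{1,h_F(J)/g\}.$$

\begin{Thm}\label{mainthm}
Let $X$ be a curve of genus $g\ge 2$ over a number field $K$. Every abelian variety $A$ over $K$ satisfies
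$$\rk\Hom_K(J,A)\le 2\cdot 10^6\cdot\dim A\cdot g^{2/3}\bigl(d_K\,h(X)\bigr)^{1/3}.$$
In particular, $\rk\End_K(J)\le 2\cdot 10^6\, g^{5/3}(d_K\, h(X))^{1/3}$.
\end{Thm}

The left-hand side is the Mordell--Weil rank of $A(K(X))/A(K)$, and the trivial bound for it is $2g\dim A$. If $X$ has good reduction at a place of norm $q$, the explicit formula gives $O(\dim A\cdot g\log q/\log g)$, compare \cite{Bru92,EHR14}. By the examples of Tate and Shafarevich \cite{TS67}, no more than a logarithm can be saved over a finite field. Theorem \ref{mainthm} saves a power of $g$ whenever $d_Kh(X)\le g^{1-\epsilon}$. It gives no information if $d_Kh(X)$ has the size of $g$.

The arithmetic part of the proof is an equidistribution statement for pullbacks of invariant forms. Fix an embedding $\sigma\colon K\to\C$ and a polarization of $A$ over $K$, and put $W=\Hom_K(J,A)\otimes\R$. Every $u\in W$ induces a linear map of the Lie algebras of $J_\sigma$ and $A_\sigma$. Pulling back the invariant Chern form of the polarization first to $J_\sigma$ and then to $X_\sigma$, we obtain a semipositive $(1,1)$-form $\mu_u$. We equip $W$ with the Euclidean norm $\|u\|^2=\int_{X_\sigma}\mu_u$. Let $\mu$ be the Arakelov form of $X_\sigma$ and $I(\cdot)$ the energy defined in Section \ref{secadelic}. Finally, let $\hat\omega^2$ be the self-intersection number of the admissible dualizing sheaf \cite{Zha93}, normalized to be invariant under base change.

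\begin{Thm}\label{energybound}
There is a positive semidefinite quadratic form $q$ on $W$ with
$$\tr q\le \frac{\dim A}{2g-2}\,\hat\omega^2$$
such that $I(\mu_u-\mu)\le 2d_K\,q(u)$ for all $u\in W$ with $\|u\|=1$.
\end{Thm}

Thus, if $\hat\omega^2$ is small, then $\mu_u$ is close to $\mu$ for \emph{every} unit vector $u$ in a large subspace of $W$. We will see, on the other hand, that every large real vector space of holomorphic forms contains a form with too much mass in some disc or annulus. The comparison of these two facts gives Theorem \ref{mainthm}.

Theorem \ref{energybound} rests on the Hodge index theorem of Faltings \cite{Fal84} and Hriljac \cite{Hri85}, in the adelic form of Yuan and Zhang \cite{YZ17}. Bounding a local energy by a global height is a familiar principle, see for example Favre and Rivera-Letelier \cite{FRL06}. The closest result for curves is the lower bound of Wilms \cite[Theorem~1.2]{Wil19} for $\hat\omega^2$ in terms of Zhang's invariant $\varphi$ \cite{Zha10}. The archimedean part of $\varphi$ is a sum of energies over all pairs from a basis of holomorphic forms. Here we need a bound for each individual $\mu_u$, and we obtain it by using the homomorphisms from $J$ to $A$.

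\subsubsection*{Outline}
Section \ref{secadelic} relates the Hodge index theorem to energies, and Section \ref{secadmissible} applies it to admissible metrics to prove Theorem \ref{energybound}. Section \ref{secforms} is purely analytic and produces the concentrated forms. The two parts are combined in Section \ref{secmain}. In Section \ref{secgenus} we bound Faltings heights of abelian varieties with prescribed factors and deduce Theorem \ref{genusbound}. The final section contains the proofs of the corollaries.

\subsubsection*{Terminology}
Curves are smooth, projective and geometrically connected. A subscript $\sigma$ denotes base change along a complex embedding $\sigma$. The stable Faltings height of an abelian variety of dimension $n$ is taken with respect to the metric $\|\alpha\|^2=2^{-n}|\int\alpha\wedge\bar\alpha|$. All arithmetic intersection numbers are divided by the degree of the number field over which they are computed. The trace and the eigenvalues of a quadratic form on a Euclidean space are those of the associated symmetric operator.

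\section{Adelic line bundles and energy}\label{secadelic}
Let $Y$ be a compact connected Riemann surface. For a real Lipschitz function $\psi$ on $Y$ we write
$$\mathcal{D}(\psi)=\frac{1}{2\pi}\int_Y d\psi\wedge *d\psi$$
for its Dirichlet integral. If $\nu$ is a smooth real $(1,1)$-form with $\int_Y\nu=0$, there is a smooth real function $f$, unique up to a constant, with $\frac{i}{\pi}\partial\bar\partial f=\nu$. The energy of $\nu$ is
$$I(\nu)=\mathcal{D}(f)=-\int_Y f\nu.$$
Its square root is a norm on the space of these forms. Integration by parts and the Cauchy--Schwarz inequality give
\begin{align}\label{cauchyschwarz}
\left(\int_Y\psi\,\nu\right)^2\le \mathcal{D}(\psi)\,I(\nu).
\end{align}

We refer to \cite{Zha95,YZ17} for integrable and nef adelic line bundles and their intersection numbers $\langle\cdot,\cdot\rangle$. Pullbacks of nef adelic line bundles are nef, and two nef adelic line bundles on a curve have non-negative intersection number. By an integrable $\R$-line bundle we mean a finite real linear combination of integrable line bundles. All metrics at archimedean places will be smooth.

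\begin{Lem}\label{hodgeindex}
Let $X$ be a curve over a number field $L$ and $\overline{\mathcal{M}}$ an integrable $\R$-line bundle of degree $0$ on $X$. Then
$$\frac{1}{[L:\Q]}\sum_{\tau\colon L\to\C}I\bigl(c_1(\overline{\mathcal{M}}_\tau)\bigr)\le-\langle\overline{\mathcal{M}},\overline{\mathcal{M}}\rangle.$$
\end{Lem}
\begin{proof}
Both sides are quadratic in the coefficients of $\overline{\mathcal{M}}$, and having degree $0$ is a rational linear condition on them. By continuity and homogeneity it suffices to treat a line bundle. Choose functions $f_\tau$ with $\frac{i}{\pi}\partial\bar\partial f_\tau=c_1(\overline{\mathcal{M}}_\tau)$, compatibly with complex conjugation. Multiplying the metric at $\tau$ by $e^{f_\tau}$ for every $\tau$ yields an integrable line bundle $\overline{\mathcal{M}}_0$ whose archimedean curvature forms vanish. By bilinearity,
$$\langle\overline{\mathcal{M}},\overline{\mathcal{M}}\rangle=\langle\overline{\mathcal{M}}_0,\overline{\mathcal{M}}_0\rangle+\frac{1}{[L:\Q]}\sum_\tau\int_{X_\tau}f_\tau\,c_1(\overline{\mathcal{M}}_\tau).$$
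The first term on the right is non-positive by the Hodge index theorem \cite[Theorem~3.2]{YZ17}, and each integral equals $-I(c_1(\overline{\mathcal{M}}_\tau))$.
\end{proof}

\section{Admissible metrics}\label{secadmissible}
We return to the curve $X$ over $K$. Choose a finite extension $L$ of $K$ such that $X_L$ has semistable reduction, such that there is a divisor $\xi$ of degree $1$ on $X_L$ for which $(2g-2)\xi$ is canonical, and such that every class in $\NS(J_{\overline{K}})$ contains a symmetric line bundle defined over $L$. Let $\iota\colon X_L\to J_L$ be the embedding $x\mapsto x-\xi$.

A symmetric line bundle on $J_L$, rigidified at the origin, carries a unique admissible adelic metric \cite[Section~2]{Zha95}. These metrics are compatible with tensor products and have translation-invariant curvature forms. Two symmetric line bundles in the same class differ by a $2$-torsion bundle. Pulling back by $\iota$, we therefore obtain a linear map $N\mapsto\hat N$ from $\NS(J_{\overline{K}})\otimes\R$ to the integrable $\R$-line bundles on $X_L$.

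The admissible metric on an ample symmetric line bundle is nef, see \cite{Zha95,YZ17} or the proof of \cite[Lemma~4.1]{Wil19}. A real class on $J$ is nef if and only if its invariant Chern form is semipositive, and it is then a limit of ample rational classes. Hence
\begin{align}\label{positivity}
\langle\hat N,\hat N'\rangle\ge 0\qquad\text{for all nef }N,N'\in\NS(J_{\overline{K}})\otimes\R.
\end{align}
For the class $\Theta$ of the principal polarization we have $\deg\hat\Theta=g$ and
\begin{align}\label{thetasquare}
\langle\hat\Theta,\hat\Theta\rangle=\frac{g}{4(g-1)}\,\hat\omega^2.
\end{align}
This formula goes back to Zhang \cite{Zha93}. In the form needed here it is the case $r=1$, $m=(1)$, $\alpha=\xi$ of \cite[Theorem~1.1]{Wil19}.

Now let $A$ be an abelian variety of dimension $a\ge 1$ over $K$, and let $\lambda$ be the class of a polarization of $A$ over $K$. The quadratic map $u\mapsto u^*\lambda$ extends to a quadratic map
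$$W=\Hom_K(J,A)\otimes\R\to\NS(J_{\overline{K}})\otimes\R,\qquad u\mapsto N_u.$$
We describe it at the embedding $\sigma$. Let $\phi_1,\dots,\phi_g$ be a basis of $H^0(X_\sigma,\Omega^1)$ which is orthonormal for $\frac{i}{2}\int\phi\wedge\bar\phi'$. It gives coordinates $z_1,\dots,z_g$ on the Lie algebra of $J_\sigma$, in which the Chern form of $\Theta$ is $\frac i2\sum_j dz_j\wedge d\bar z_j$. The pullback of this form to $X_\sigma$ is $g\mu$. Choose coordinates $w_1,\dots,w_a$ on the Lie algebra of $A_\sigma$ in which the Chern form of $\lambda$ is $\frac i2\sum_k dw_k\wedge d\bar w_k$.

An element $u\in W$ acts on the Lie algebras by a complex $a\times g$ matrix $U$. It is determined by $U$, since $W$ embeds into $\Hom(H_1(J_\sigma,\R),H_1(A_\sigma,\R))$. The class $N_u$ corresponds to the hermitian form $x\mapsto|Ux|^2$, so it is nef. Moreover,
\begin{align}\label{muu}
\mu_u=\frac i2\sum_{k=1}^a u_k\wedge\bar u_k,\qquad\text{where } u_k=\sum_{j=1}^gU_{kj}\phi_j,
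\end{align}
and $\deg\hat N_u=\|u\|^2=\sum_{k,j}|U_{kj}|^2$. In this way $W$ becomes a real subspace of $H^0(X_\sigma,\Omega^1)^{a}$.

\begin{Lem}\label{domination}
If $e_1,\dots,e_n$ is an orthonormal basis of $W$, then $2a\Theta-\sum_{i=1}^nN_{e_i}$ is nef.
\end{Lem}
\begin{proof}
Let $U_i$ be the matrix of $e_i$ and let $x\in\C^g$. The real linear map $W\to\C^a$, $u\mapsto Ux$, has operator norm at most $|x|$ and rank at most $2a$. Its squared Hilbert--Schmidt norm $\sum_i|U_ix|^2$ is therefore at most $2a|x|^2$. This says that the hermitian form of $2a\Theta-\sum_iN_{e_i}$ is positive semidefinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energybound}]
We put $q(u)=\frac1g\langle\hat N_u,\hat\Theta\rangle$. This quadratic form is positive semidefinite by (\ref{positivity}). Lemma \ref{domination}, together with (\ref{positivity}) and (\ref{thetasquare}), gives
$$\tr q=\frac1g\sum_{i=1}^n\langle\hat N_{e_i},\hat\Theta\rangle\le\frac{2a}{g}\langle\hat\Theta,\hat\Theta\rangle=\frac{a}{2g-2}\,\hat\omega^2.$$

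Let $\|u\|=1$. Then $\overline{\mathcal{M}}=\hat N_u-\frac1g\hat\Theta$ has degree $0$, and (\ref{positivity}) shows that
$$-\langle\overline{\mathcal{M}},\overline{\mathcal{M}}\rangle=2q(u)-\langle\hat N_u,\hat N_u\rangle-\frac{1}{g^2}\langle\hat\Theta,\hat\Theta\rangle\le 2q(u).$$
Consider an embedding $\tau\colon L\to\C$ extending $\sigma$. The curve $X$, the polarization $\lambda$ and the homomorphisms spanning $W$ are defined over $K$, and the map $\iota_\tau$ depends on $\tau$ only through a translation. Hence $c_1(\overline{\mathcal{M}}_\tau)=\mu_u-\mu$ for each of these $[L:K]$ embeddings. Keeping only these terms in Lemma \ref{hodgeindex}, we get $\frac{1}{d_K}I(\mu_u-\mu)\le 2q(u)$.
\end{proof}

We close the section with the standard comparison of $\hat\omega^2$ with the Faltings height.

\begin{Lem}\label{noether}
We have $\hat\omega^2\le 30\,g\,h(X)$.
\end{Lem}
\begin{proof}
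By \cite{Zha93}, the number $\hat\omega^2$ is at most the Arakelov self-intersection number $\omega_{\mathrm{Ar}}^2$ of the dualizing sheaf of the minimal regular model of $X_L$. In the arithmetic Noether formula \cite{Fal84,Mor89} the finite places contribute non-negatively, so that
$$12\,h_F(J)\ge\omega_{\mathrm{Ar}}^2+\frac{1}{[L:\Q]}\sum_{\tau\colon L\to\C}\delta(X_\tau)-4g\log(2\pi).$$
Wilms \cite{Wil17} proved that Faltings' invariant satisfies $\delta(X_\tau)>-2g\log(2\pi^4)$. As $2\log(2\pi^4)+4\log(2\pi)<18$, we obtain $\hat\omega^2\le 12h_F(J)+18g\le 30\,g\,h(X)$.
\end{proof}

\section{Concentration of holomorphic forms}\label{secforms}
In this section $Y$ is any compact connected Riemann surface of genus $g\ge 2$. For $u=(u_1,\dots,u_a)\in H^0(Y,\Omega^1)^a$ we define $\mu_u$ by (\ref{muu}) and put $\|u\|^2=\int_Y\mu_u$. The aim is the following estimate. It is essential that its constants do not depend on the geometry of $Y$.

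\begin{Pro}\label{concentration}
Let $V\subseteq H^0(Y,\Omega^1)^a$ be a real subspace of dimension $n\ge 10^5a$. Then $V$ contains unit vectors $u,u'$ with
$$I(\mu_u-\mu_{u'})\ge 10^{-15}\left(\frac{n}{ag}\right)^2.$$
\end{Pro}

We first cover $Y$ by standard pieces. A \emph{patch} is an open subset $P\subseteq Y$ together with a holomorphic coordinate $z$ which identifies $P$ either with the disc $\{|z|<e^3\}$ or with an annulus $\{|\log|z||<T+3\}$ for some $T>0$. The \emph{core} $P^\circ$ is the subset $\{|z|<1\}$ in the first case and $\{|\log|z||<T\}$ in the second.

\begin{Lem}\label{covering}
There is a family of at most $4\cdot10^5g$ patches whose cores cover $Y$, such that no point lies in more than $2000$ of the patches.
\end{Lem}
\begin{proof}
We use the hyperbolic metric and the collar theorem \cite[Theorems~4.1.1 and 4.1.6]{Bus92}. There are at most $3g-3$ simple closed geodesics of length $\ell\le 2\operatorname{arsinh}1$. They have pairwise disjoint collars, isometric to $\{|\rho|<w\}\times\R/\Z$ with the metric $d\rho^2+\ell^2\cosh^2\!\rho\,dt^2$, where $\cosh w=\coth(\ell/2)$. The injectivity radius $r$ is at least $\operatorname{arsinh}1$ outside the collars, and inside a collar it satisfies $\sinh r=\sinh(\ell/2)\cosh\rho$.

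Consider a collar with $\ell<\frac13$ and define $\rho_0>0$ by $\ell\cosh\rho_0=\frac13$. Then
$$\ell\cosh(\rho_0+1)\le e/3<1<\ell\cosh w,$$
so $\rho_0+1<w$. The collar has a holomorphic coordinate $z$ with
$$\log|z|=\int_0^\rho\frac{2\pi\,ds}{\ell\cosh s},$$
and this function increases by more than $2\pi>3$ between $\rho_0$ and $\rho_0+1$. Hence the collar contains an annular patch with core $\{|\rho|<\rho_0\}$.

Let $Y'$ be the complement of these cores. On $Y'$ we have $\sinh r\ge\frac16$, so $r>\frac17$. Define $\eta$ by $\tanh\eta=e^{-3}\tanh\frac{1}{14}$, so that $0.00355<\eta<0.00356$. For $p\in Y'$, the ball of radius $\frac17$ around $p$ is a patch whose core is the ball of radius $2\eta$. We take these patches for the points of a maximal subset of $Y'$ with mutual distances at least $2\eta$. Their cores cover $Y'$.

The balls of radius $\eta$ around the chosen points are disjoint, and each has area at least $\pi\eta^2$. Since $Y$ has area $4\pi(g-1)$, there are at most $4(g-1)/\eta^2<3.2\cdot10^5g$ of them. If a point $y$ lies in $k$ of the disc patches, then $k$ of these small balls lie in the ball of radius $\frac17+\eta$ around $y$. That ball has area less than $0.07$, so $k<1800$. Adding the at most $3g-3$ disjoint annular patches gives the lemma.
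\end{proof}

The next lemma says that, apart from a very small error, the mass of a core is a quadratic form of rank at most $6a$.

\begin{Lem}\label{lowrank}
For every patch $P$ there is a positive semidefinite quadratic form $Q$ of rank at most $6a$ on the real vector space $H^0(Y,\Omega^1)^a$ such that, for all $u$,
$$Q(u)\le\int_{P^\circ}\mu_u\le Q(u)+e^{-12}\int_P\mu_u.$$
\end{Lem}
\begin{proof}
On $P$ we expand $u=\sum_jc_j(u)z^j\frac{dz}{z}$ with $c_j(u)\in\C^a$. Here $j$ runs over the positive integers if $P$ is a disc and over all integers if $P$ is an annulus. The terms are orthogonal on $P$ and on $P^\circ$, so
$$\int_{P^\circ}\mu_u=\sum_j\alpha_j|c_j(u)|^2,\qquad\int_P\mu_u=\sum_j\beta_j|c_j(u)|^2$$
with positive numbers $\alpha_j,\beta_j$. For a disc we have $\alpha_j/\beta_j=e^{-6j}$. For an annulus and $j\ne0$ we have
$$\frac{\alpha_j}{\beta_j}=\frac{\sinh(2|j|T)}{\sinh(2|j|(T+3))}\le e^{-6|j|}.$$
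Therefore $Q(u)=\sum_{|j|\le1}\alpha_j|c_j(u)|^2$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{concentration}]
For an open set $\Omega\subseteq Y$, let $t(\Omega)$ be the trace of the quadratic form $u\mapsto\int_\Omega\mu_u$ on $V$. This is a measure of total mass $n$. Summing over the patches of Lemma \ref{covering}, we find
$$\sum_Pt(P^\circ)\ge n\ge\sum_P\left(\frac{t(P)}{4000}+\frac{n}{8\cdot10^5g}\right).$$
Hence there is a patch $P$ for which $t_0=t(P^\circ)$ satisfies
\begin{align}\label{goodpatch}
t(P)\le4000\,t_0\qquad\text{and}\qquad t_0\ge\frac{n}{8\cdot10^5g}.
\end{align}

Let $Q$ be the form given by Lemma \ref{lowrank} for this patch. Its restriction to $V$ has trace at least $t_0-4000e^{-12}t_0\ge t_0/2$ and rank at most $6a$. An eigenvector for the largest eigenvalue is therefore a unit vector $u\in V$ with
$$\int_{P^\circ}\mu_u\ge Q(u)\ge\frac{t_0}{12a}.$$
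By (\ref{goodpatch}) and $n\ge10^5a$, there is also a unit vector $u'\in V$ with
$$\int_P\mu_{u'}\le\frac{t(P)}{n}\le\frac{4000\,t_0}{10^5a}\le\frac{t_0}{24a}.$$

Let $\psi\colon Y\to[0,1]$ be the function which equals $1$ on $P^\circ$, decreases to $0$ linearly in $\log|z|$ over an interval of length $1$ at each boundary circle of $P^\circ$, and vanishes elsewhere. It is supported in $P$. Each boundary circle contributes $1$ to $\mathcal{D}(\psi)$, so $\mathcal{D}(\psi)\le2$. Moreover,
$$\int_Y\psi\,(\mu_u-\mu_{u'})\ge\frac{t_0}{24a}\ge\frac{n}{2\cdot10^7ag}.$$
Now (\ref{cauchyschwarz}) gives $I(\mu_u-\mu_{u'})\ge\frac{1}{8\cdot10^{14}}\bigl(\frac{n}{ag}\bigr)^2$, which proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{secmain}
Let $a=\dim A\ge1$ and $n=\dim W=\rk\Hom_K(J,A)$, and put $m=n/a$. We prove the more precise bound
\begin{align}\label{omegabound}
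m\le\max\left\{2\cdot10^5,\ 4\cdot10^5\,(d_K\,g\,\hat\omega^2)^{1/3}\right\}.
\end{align}

We may assume $m\ge2\cdot10^5$. Since $2g-2\ge g$, the form $q$ of Theorem \ref{energybound} has trace at most $a\hat\omega^2/g$. Its eigenvalues are non-negative, so at least half of them are at most twice their mean. Hence there is a subspace $V\subseteq W$ with $\dim V\ge n/2$ such that
$$q(u)\le\frac{2\hat\omega^2}{mg}\qquad\text{for all unit vectors }u\in V.$$
Theorem \ref{energybound} and the triangle inequality for $\sqrt{I}$ show that
$$I(\mu_u-\mu_{u'})\le\frac{16\,d_K\,\hat\omega^2}{mg}$$
for all unit vectors $u,u'\in V$.

On the other hand, $\dim V\ge10^5a$, so Proposition \ref{concentration} applies to $V\subseteq H^0(X_\sigma,\Omega^1)^a$. We conclude that
$$10^{-15}\left(\frac{m}{2g}\right)^2\le\frac{16\,d_K\,\hat\omega^2}{mg}.$$
This reads $m^3\le64\cdot10^{15}d_K\,g\,\hat\omega^2$, which gives (\ref{omegabound}). Theorem \ref{mainthm} follows from (\ref{omegabound}) and Lemma \ref{noether}, because $4\cdot10^5\cdot30^{1/3}<2\cdot10^6$. \qed

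\section{Proof of Theorem \ref{genusbound}}\label{secgenus}
Let $B$ be an abelian variety of dimension $b$ over $K$ and put
$$H=\max\{1,h_F(B)\}+\log d_K.$$
We denote by $\mathcal{C}$ the class of abelian varieties over $K$ which are $K$-isogenous to an abelian subvariety of a power of $B$. In this section, implied constants are effective and depend only on $b$. To apply Theorem \ref{mainthm} we need a bound for the heights in $\mathcal{C}$ which is linear in the dimension.

We use the following facts about abelian varieties over $K$.
\begin{enumerate}
\item[(i)] The height $h_F$ is additive in products. If $A\to A'$ is an isogeny of degree $N$, then $|h_F(A)-h_F(A')|\le\frac12\log N$, and $h_F(A)-h_F(A')$ is a rational linear combination of the numbers $\log p$ for the primes $p\mid N$. See \cite[Lemma~5]{Fal83}.
\item[(ii)] The quotient $h_F(A)/\dim A$ is bounded below by an absolute constant. This is due to Bost, see the appendix of \cite{GR14a}.
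\item[(iii)] If $A$ and $A'$ are $K$-isogenous, there is a $K$-isogeny $A\to A'$ of degree at most $(2d_K\max\{1,h_F(A)\})^\kappa$, where $\kappa$ is effective and depends only on $\dim A$. This is the isogeny estimate of Masser and W\"ustholz \cite{MW93}, in the form given by Gaudron and R\'emond \cite[Th\'eor\`eme~1.4]{GR14b}.
\end{enumerate}
We cannot apply (iii) to $J$ itself, because $\kappa$ grows too quickly with the dimension. We apply it instead to an auxiliary variety of bounded dimension. The passage from isogeny estimates to the index of the Galois algebra is well known, see \cite{MW95,GR23}. We include the argument for completeness.

\begin{Pro}\label{heightbound}
Every $A\in\mathcal{C}$ satisfies $h_F(A)\le O(H\dim A)$.
\end{Pro}
\begin{proof}
\emph{Step 1: Small dimension.} Let $B_1\times\dots\times B_s$ be a product of $K$-simple abelian varieties which is $K$-isogenous to $B$. By (i) and (iii) we have $\sum_ih_F(B_i)\le O(H)$, and then $h_F(B_i)\le O(H)$ for each $i$ by (ii). Every member of $\mathcal{C}$ is $K$-isogenous to a product of copies of the $B_i$. Using (i) and (iii) again, we see that the members of $\mathcal{C}$ of dimension at most $2b^2$ have height at most $O(H)$. Any two of them which are $K$-isogenous are thus connected by a $K$-isogeny of degree at most $e^{O(H)}$.

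\emph{Step 2: The Galois algebra.} Fix an embedding of $\overline K$ into $\C$ and write $H_1(A)=H_1(A(\C),\Q)$. Let $\mathfrak{A}$ be the commutant of the semisimple algebra $\End_K(B)\otimes\Q$ in $\End(H_1(B))$. It is a semisimple $\Q$-algebra of dimension at most $4b^2$, and it acts naturally on $H_1(A)$ for every $A\in\mathcal{C}$. By the double centralizer theorem,
\begin{align}\label{centralizer}
\Hom_K(A,A')\otimes\Q=\Hom_{\mathfrak{A}}(H_1(A),H_1(A'))\qquad\text{for }A,A'\in\mathcal{C}.
\end{align}
In particular, the $H_1(B_i)$ are simple $\mathfrak{A}$-modules. Every simple module occurs among them, since $H_1(B)$ is faithful. Hence there is $C\in\mathcal{C}$ with $H_1(C)\cong\mathfrak{A}$ as a left module, and $\dim C\le2b^2$.

Choose a maximal order $\mathfrak{O}$ of $\mathfrak{A}$ containing the stabilizer of the lattice $H_1(B(\C),\Z)$. For a lattice $\Lambda$ we write $\widehat\Lambda=\Lambda\otimes\widehat\Z$. The Galois action on the adelic Tate module of $B$ commutes with $\End_K(B)$, so it generates a closed $\widehat\Z$-subalgebra $R\subseteq\widehat{\mathfrak{O}}$. For every $A\in\mathcal{C}$, the Galois group acts on the adelic Tate module of $A$ through $R$. Thus every lattice $\Lambda\subseteq H_1(A)$ for which $\widehat\Lambda$ is $R$-stable is the integral homology of an abelian variety over $K$ which is $K$-isogenous to $A$.

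We claim that there is a positive integer $N$ with
\begin{align}\label{conductor}
N\widehat{\mathfrak{O}}\subseteq R\qquad\text{and}\qquad\log N\le O(H).
\end{align}
For $k\ge1$ put $\mathfrak{O}_k=\mathfrak{O}\cap(R+k!\,\widehat{\mathfrak{O}})$. The lattices $\mathfrak{O}$ and $\mathfrak{O}_k$ in $\mathfrak{A}\cong H_1(C)$ have $R$-stable completions. By Step 1, there is a $K$-isogeny from the first corresponding variety to the second, of some degree $N_k\le e^{O(H)}$. By (\ref{centralizer}) it is right multiplication by an element $x\in\mathfrak{A}$. So $\mathfrak{O}x$ is a sublattice of index $N_k$ in $\mathfrak{O}_k$. As $1\in\mathfrak{O}_k$, we get $N_k\in\mathfrak{O}x$, and therefore
$$N_k\mathfrak{O}\subseteq\mathfrak{O}x\subseteq\mathfrak{O}_k.$$
Some integer $N$ equals $N_k$ for infinitely many $k$. Since $R$ is closed, this $N$ satisfies (\ref{conductor}).

\emph{Step 3: Arbitrary dimension.} Let $A\in\mathcal{C}$ and $\Lambda=H_1(A(\C),\Z)$. By (\ref{conductor}), the lattice $\Lambda'=\mathfrak{O}\Lambda$ satisfies $N\Lambda'\subseteq\Lambda\subseteq\Lambda'$. It defines an abelian variety $A'$ over $K$ and an isogeny $A\to A'$ of degree at most $N^{2\dim A}$. Hence
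$$h_F(A)\le h_F(A')+\dim A\cdot\log N.$$
In the same way we find varieties $B_i'$, $K$-isogenous to $B_i$, whose integral homology is $\mathfrak{O}$-stable. Let $A''$ be a product of copies of the $B_i'$ which is $K$-isogenous to $A$, and let $\Lambda''$ be its integral homology. Step 1 gives $h_F(A'')\le O(H\dim A)$. It remains to show that $h_F(A')=h_F(A'')$.

Let $p$ be a prime. Lattices over the maximal order $\mathfrak{O}\otimes\Z_p$ are isomorphic as soon as they become isomorphic over $\Q_p$, see \cite[\S18]{Rei75}. Thus $\Lambda'\otimes\Z_p\cong\Lambda''\otimes\Z_p$. Approximating such an isomorphism, we obtain an $\mathfrak{O}$-linear map $\Lambda'\to\Lambda''$ which is bijective modulo $p$. By (\ref{centralizer}) it is an isogeny $A'\to A''$ of degree prime to $p$. The logarithms of the primes are linearly independent over $\Q$, so (i) shows that the coefficient of $\log p$ in $h_F(A')-h_F(A'')$ vanishes. This holds for every $p$, and the two heights agree.
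\end{proof}

\begin{proof}[Proof of Theorem \ref{genusbound}]
By assumption $J\in\mathcal{C}$. So $J$ is $K$-isogenous to a product of at least $g/b$ simple factors, each admitting a non-zero $K$-homomorphism to $B$. Theorem \ref{mainthm} gives
$$g/b\le\rk\Hom_K(J,B)\le2\cdot10^6\,b\,g^{2/3}(d_K\,h(X))^{1/3},$$
that is, $g\le8\cdot10^{18}b^6\,d_K\,h(X)$. By Proposition \ref{heightbound} we have $h(X)\le O(H)$, and the theorem follows.
\end{proof}

\section{Finiteness and maximal correspondences}
It remains to deduce the two corollaries stated in the introduction.

\begin{proof}[Proof of Corollary \ref{shafarevich}]
By Faltings \cite{Fal83}, there are only finitely many $K$-isogeny classes of abelian varieties of dimension at most $b$ with good reduction outside $S$. Let $B$ be the product of a set of representatives. Isogeny factors inherit good reduction, so every Jacobian in question is $K$-isogenous to an abelian subvariety of a power of $B$. Theorem \ref{genusbound} therefore bounds the genus. For each fixed genus, finiteness follows from the Shafarevich conjecture for principally polarized abelian varieties, proved in \cite{Fal83}, and Torelli's theorem.
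\end{proof}

\begin{proof}[Proof of Corollary \ref{maximal}]
Let $\mathcal{O}$ be an order of discriminant $D$ in an imaginary quadratic field $F$, and let $E$ be an elliptic curve with geometric endomorphism ring $\mathcal{O}$. By the class number formula and Siegel's theorem,
$$|D|^{1/2-\epsilon}\ll_\epsilon\#\mathrm{Pic}(\mathcal{O})\ll_\epsilon|D|^{1/2+\epsilon}.$$
We also have $\max\{1,h_F(E)\}\ll_\epsilon|D|^\epsilon$. For the maximal order this follows from the Chowla--Selberg formula and Siegel's theorem. In general, $E$ is isogenous to a curve with maximal order by an isogeny whose degree is the conductor of $\mathcal{O}$, and we apply (i).

If $E$ is defined over $K$, then $d_K\ge\#\mathrm{Pic}(\mathcal{O})$, so $\max\{1,h_F(E)\}\ll_\epsilon d_K^\epsilon$. Part (a) now follows from Theorem \ref{genusbound} with $B=E$.

For (b), let $\mathcal{O}$ be the centre of $\End(J)$. As $J$ is isogenous to a power of a CM elliptic curve, $\mathcal{O}$ is an imaginary quadratic order which acts on the Lie algebra of $J$ by scalars. Put $E=\C/\mathcal{O}$. A free $\mathcal{O}$-submodule of rank $g$ in $H_1(J,\Z)$ gives an isomorphism $J\cong E^g/G$, where $G$ is a finite $\mathcal{O}$-submodule of $E^g$.

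Choose a model of $E$ over the ring class field $K_0=F(j(E))$. Its endomorphisms are defined over $K_0$, and the Galois group of $K_0$ acts on its torsion points through $\widehat{\mathcal{O}}^\times$. Hence $G$ is Galois stable and $J$ has a model $J_0=E^g/G$ over $K_0$. Both $J_0$ and its dual are $K_0$-isogenous to $E^g$, so all homomorphisms between them are defined over $K_0$. This applies in particular to the principal polarization.

By the precise form of Torelli's theorem \cite[Appendix]{Lau01}, the curve $X$ has a model over $K_0$ whose Jacobian becomes isomorphic to $J_0$ over an extension $K$ with $[K:K_0]\le2$. Then $d_K\le4\,\#\mathrm{Pic}(\mathcal{O})$, and Theorem \ref{genusbound} with $B=E_K$ gives $g\ll_\epsilon|D|^{1/2+\epsilon}$.
\end{proof}

\end{document}
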